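\documentclass{amsart}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{microtype,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{question}{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\rhobar}{\overline\rho}
\newcommand{\bV}{\overline V}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\BdR}{B_{\mathrm{dR}}}
\newcommand{\Bcris}{B_{\mathrm{cris}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
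\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\numberwithin{equation}{section}

\title[Crystalline lifts over the Witt vectors]
{Crystalline lifts of mod $p$ Galois representations over the Witt vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K/\Qp$ be finite, with ramification index $e$ and residue field $\F_q$, and let $k$ be a finite field of characteristic $p$. We show that each continuous representation $G_K\to\GL_n(k)$ is the reduction of a potentially crystalline representation $G_K\to\GL_n(W(k))$ with regular Hodge--Tate weights. The lift can be taken crystalline for all residual representations if and only if $\gcd(e,q-1,|k|-1)=1$. Over a coefficient field containing $K$, regular crystalline lifts always exist without extension of scalars.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

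Let $K$ be a finite extension of $\Qp$ with absolute Galois group $G_K$, ramification index $e$ and residue field $\F_q$. Let $k$ be a finite field of characteristic $p$, with ring of Witt vectors $W(k)$. A continuous representation $\rhobar:G_K\to\GL_n(k)$ can be lifted in two ways. Luo \cite{Luo} lifts it to $W(k)$, with no condition from $p$-adic Hodge theory. Emerton and Gee \cite{EG} lift it to a crystalline representation with regular Hodge--Tate weights, over an unspecified extension of the coefficients.

\begin{question}
Does $\rhobar$ have a regular crystalline, or at least potentially crystalline, lift with coefficients in $W(k)$ itself?
\end{question}

Our main theorem shows that the potentially crystalline lift always exists, and determines the pairs $(K,k)$ for which the crystalline lift always exists. There is no restriction on $p$, $n$ or $\rhobar$.

\begin{theorem}\label{thm:main}
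Let $\rhobar:G_K\to\GL_n(k)$ be a continuous representation.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item There is a lift $G_K\to\GL_n(W(k))$ of $\rhobar$ which has regular Hodge--Tate weights and becomes crystalline over a finite tamely ramified extension of $K$.
\item If $\gcd(e,q-1,|k|-1)=1$, for instance if $K/\Qp$ is unramified, then $\rhobar$ has a regular crystalline lift $G_K\to\GL_n(W(k))$. If this gcd is not $1$, then for every $n\geq1$ some $\rhobar$ has no crystalline lift to $\GL_n(W(k))$.
\item Let $F/\Qp$ be any finite extension with residue field $k$ into which $K$ embeds. Then $\rhobar$ has a regular crystalline lift $G_K\to\GL_n(\cO_F)$.
\end{enumerate}
\end{theorem}

The obstruction in (ii) comes from the determinant. For absolutely irreducible representations there is no other.

\begin{theorem}\label{thm:det}
Suppose that every composition factor of $\rhobar$ is absolutely irreducible and that its determinant has a crystalline lift to $W(k)^\times$. Then $\rhobar$ has a regular crystalline lift to $\GL_n(W(k))$.
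\end{theorem}

When the gcd is not $1$, we do not know whether the determinant is the only obstruction for an arbitrary individual $\rhobar$.

\subsection{Relation to previous work}

Over a prescribed coefficient ring, B\"ockle \cite{Boc03} constructed lifts to $W(k)/p^2$. Luo \cite[Theorem~1.1]{Luo} obtained lifts to $W(k)$ for all local fields, by an induction along the socle filtration. Theorem~\ref{thm:main} strengthens Luo's theorem for $p$-adic fields, and that induction is our starting point.

After extending the coefficients, Muller \cite{Mul} constructed crystalline lifts for $n\le3$, and Gee, Herzig, Liu and Savitt \cite{GHLS} constructed them for peu ramifi\'ee representations. Both use unramified twists to lift extension classes, as we do in Section~\ref{sec:perturb}. The general case is due to Emerton and Gee \cite[Theorem~6.4.4]{EG}, whose proof uses the moduli stack of $(\varphi,\Gamma)$-modules. Theorem~\ref{thm:main}(iii) gives their existence statement without the stack, over the compositum of $K$ and $W(k)[1/p]$. They can also bound the weights or arrange potential diagonalizability, and we do not address these refinements.

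Our construction of crystalline representations belongs to the tradition of explicit $\varphi$-modules \cite{BLZ,BL}. The use of a connection in the variable $[\varpi^\flat]$ goes back to Breuil and to Kisin \cite{Kis}, and its approximation by a rational connection appears in \cite{LLHLM}. Caruso and Savitt \cite{CS} observed that, over a ramified field, the tame inertia weights of a semistable $\Qp$-representation can differ from those predicted by the Hodge--Tate weights. We exploit this phenomenon in the proof of (ii).

\subsection{Sketch of the proof}

We first run Luo's induction so that the $i$th socle layer lifts to $T_i(-i)$, with $T_i$ of finite image. Adjacent layers then differ by the cyclotomic character, which obstructs deformations. If the monodromy between the layers is generic, unramified twists absorb the obstruction, and we can move to a lift in which no two layers differ by one Tate twist. Every small perturbation of the composition factors of this lift extends to the whole representation. It therefore suffices to approximate an irreducible tame representation $U$, to arbitrary $p$-adic precision and over the same field, by regular (potentially) crystalline ones.

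Twists by characters do not achieve this, already when $U$ is unramified. Instead we write down a differential equation $\vartheta Y=p^NYA$ in $u=[\varpi^\flat]$, singular only at $u=0,\varpi,\infty$, which has an algebraic solution $Y$. We view $Y$ as a period matrix on an annulus covering the Fargues--Fontaine curve. Its exponents at $\varpi$ are the Hodge--Tate weights, and its expansions at $0$ and $\infty$ are glued by Frobenius. The factor $p^N$ makes $Y$ nearly Galois equivariant, so the resulting representations tend to $U$. The required solutions are incomplete beta integrals and Pad\'e approximants to a binomial function.

\subsection{Notation and conventions}

We write $I_K$ for inertia, $K_0$ for the maximal unramified subfield of $K$, and $\breve K_0=W(\overline\F_q)[1/p]$. The cyclotomic character $\eps$ has Hodge--Tate weight $1$, and $V(j)=V\otimes\eps^j$. The letter $F$ denotes a finite extension of $\Qp$ with residue field $k$. Representations and cochains are continuous.

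An $F$-representation $V$ is \emph{regular} if it is Hodge--Tate and, for each embedding $\iota:F\to\mathbb C_p$, the weights of $V\otimes_{F,\iota}\mathbb C_p$ are distinct. This is the usual condition on labelled weights. We call $V$ \emph{tame} if $I_K$ acts through a finite group of order prime to $p$. Limits of representations are uniform limits of homomorphisms $G_K\to\GL(V)$. If $\rho$ stabilizes a lattice, so does every representation close enough to $\rho$, with the same reduction.

\section{Perturbing triangular representations}\label{sec:perturb}

Recall that $H^3(G_K,-)=0$. By Tate duality,
\begin{equation}\label{eq:H2}
 H^2(G_K,T(j))=0\qquad\text{if $T$ is tame and $j\neq1$.}
\end{equation}
Fix an unramified surjective homomorphism $\nu:G_K\to\Zp$.

Let $\rho$ be a block upper triangular $F$-representation with block diagonal part $\lambda$. Let $\fn$ be the space of strictly block upper triangular matrices, with $G_K$ acting by conjugation through $\rho$. If $x$ is block diagonal and commutes with $\lambda$, then the coboundary $d(\nu x)$ takes values in $\fn$. Denote its class in $H^2(G_K,\fn)$ by $\partial x$.

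\begin{lemma}\label{lem:newton}
Let $\fa$ be a space of block diagonal matrices commuting with $\lambda$, such that $\partial:\fa\to H^2(G_K,\fn)$ is surjective. Let $\lambda_N\to\lambda$ be block diagonal representations commuting with $\fa$. Then for large $N$ there are $x_N\to0$ in $\fa$ and block upper triangular representations $\rho_N\to\rho$ with diagonal part $\exp(\nu x_N)\lambda_N$.
\end{lemma}

\begin{proof}
Give cochains the supremum norm. For small $y=(x,b)\in\fa\oplus C^1(G_K,\fn)$, put
\begin{align*}
 f(g)&=(1+b(g))\exp(\nu(g)x)\lambda_N(g)\lambda(g)^{-1}\rho(g),\\
 E_N(y)(g,h)&=f(g)f(h)f(gh)^{-1}-1 .
\end{align*}
The diagonal part of $f$ is a homomorphism, so $E_N(y)\in C^2(G_K,\fn)$. Let $\mathcal L(y)=d(\nu x+b)$. There is a constant $C$ such that, for small $\delta$ and $\|\lambda_N-\lambda\|,\|y\|,\|y'\|\le\delta$,
\begin{align*}
 \|E_N(y+y')-E_N(y)-\mathcal L(y')\|&\le C\delta\|y'\|,\\
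 \|dE_N(y)\|&\le C\delta\|E_N(y)\|.
\end{align*}
The first estimate comes from expanding the products. The second comes from the identity $\Phi(g,h)\Phi(gh,h')=f(g)\Phi(h,h')f(g)^{-1}\Phi(g,hh')$ for $\Phi=1+E_N(y)$.

The image of $\mathcal L$ is $Z^2$ by hypothesis, and $d(C^2)=Z^3$ is closed. By the open mapping theorem, after enlarging $C$, each $E\in C^2$ can be written as $E'-\mathcal L(y')$ with $\|y'\|\le C\|E\|$ and $\|E'\|\le C\|dE\|$. Taking $E=E_N(y)$ gives $\|E_N(y+y')\|\le C^2\delta\|E_N(y)\|$. Fix $\delta$ with $C^2\delta<1$, and iterate from $y=0$. Since $E_N(0)\to0$, for large $N$ the iteration converges to a zero $y_N$ of $E_N$ with $\|y_N\|\le C\|E_N(0)\|$.
\end{proof}

We use two results from \cite{Luo}.
\begin{enumerate}[label=(L\arabic*),leftmargin=3em]
\item Each irreducible $k$-representation $\sigma$ has a $W(k)$-lift $M_\sigma$, factoring through the image of $\sigma$, for which $\End_{G_K}(M_\sigma)\to\End_{G_K}(\sigma)$ is onto. This is \cite[Corollary~2.2 and its proof]{Luo}, and rests on theorems of Isaacs and Schmid.
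\item Let $S,Q$ be $W(k)$-lattices with $G_K$-action. If every equivariant map $S/p\to (Q/p)(1)$ lifts to an equivariant map $S\to Q(1)$, then every extension of $Q/p$ by $S/p$ lifts to an extension of $Q$ by $S$. This is \cite[Proposition~3.2]{Luo}.
\end{enumerate}
Wild inertia acts trivially on $\sigma$, so $M_\sigma$ is tame.

\begin{proposition}\label{prop:nonres}
Let $\bV$ be a $k$-representation of $G_K$. There are a $W(k)$-lift $V$ of $\bV$ and an integer $s\ge2$ such that each composition factor of $V[1/p]$ has the form $U(b)$, with $U$ tame and $b\in s\Z$. The semisimplified reduction of each $U$ is a multiple of a Tate twist of a composition factor of $\bV$.
\end{proposition}

\begin{proof}
Take $F=W(k)[1/p]$. Write the layers of the socle filtration of $\bV$, starting with the socle, as $\overline T_i(-i)$ for $1\le i\le l$. Fix one $M_\sigma$ for each $\sigma$, and lift the semisimple representation $\overline T_i$ to the corresponding sum $T_i$ of the $M_\sigma$.

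We lift the quotient of $\bV$ with layers $i,\dots,l$ to a lattice $Q_i$ with layers $T_i(-i),\dots,T_l(-l)$, by descending induction on $i$. A map $\overline T_i(-i)\to(Q_{i+1}/p)(1)$ lands in the socle $\overline T_{i+1}(-i)$, so it lifts by (L1). Thus (L2) provides $Q_i$. We remain free to change its class by any element of $pH^1(G_K,\Hom(Q_{i+1},T_i(-i)))$.

Put $H_i=\Hom(T_{i+1},T_i)[1/p]$. Layers $i$ and $i+1$ define a class $c_i\in H^1(G_K,H_i(1))$, and we set
\[
 N_i=c_i\cup\nu\in H^2(G_K,H_i(1))=H_i^{G_K}.
\]
The restriction map
\[
 H^1(G_K,\Hom(Q_{i+1},T_i(-i)))[1/p]\longrightarrow H^1(G_K,H_i(1))
\]
is onto by \eqref{eq:H2}, and cup product with $\nu$ is onto by Tate duality. So, whatever the earlier choices, $N_i$ can take any value in some nonempty open subset of $H_i^{G_K}$. The attainable tuples $(N_i)$ are therefore Zariski dense in $\mathcal N=\bigoplus_iH_i^{G_K}$.

Let $\fa=\bigoplus_i\End_{G_K}(T_i)[1/p]$. Over $\overline F$, the space $\mathcal N$ with its action of $\fa^\times$ is a product of representation spaces of quivers of type $A$. It has finitely many orbits, hence an open one. We choose the $Q_i$ with $(N_i)$ in the open orbit. As the characteristic is zero, the map
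\begin{equation}\label{eq:orbit}
 \fa\longrightarrow\mathcal N,\qquad (x_i)\longmapsto(N_ix_{i+1}-x_iN_i)
\end{equation}
is then surjective.

Let $\rho$ be the action on $Q_1[1/p]$. By \eqref{eq:H2}, projection to the first superdiagonal identifies $H^2(G_K,\fn)$ with $\mathcal N$. Since $d(\nu x)(g,h)=\nu(h)(\rho(g)x\rho(g)^{-1}-x)$, this identifies $\partial$ with \eqref{eq:orbit}. Apply Lemma~\ref{lem:newton} to $\lambda_N=\bigoplus_iT_i(-is_N)$, where $s_N=1+(p-1)p^N$. For large $N$ we get a lift of $\bV$ with layers $T_i'(-is_N)$, where $T_i'$ is $T_i$ with its action multiplied by $\exp(\nu x_N)$. This change affects neither inertia nor the reduction, and it preserves the isotypic summands of $T_i$. Both assertions follow.
\end{proof}

\begin{proposition}\label{prop:reduce}
Let $V$ be as above and let $K'/K$ be finite. Write the composition factors of $V\otimes_{W(k)}F$ as $U_j(b_j)$, with $U_j$ tame and $b_j\in s\Z$. Suppose that each $U_j$ is a limit of regular $F$-representations of $G_K$ that are crystalline over $K'$. Then $\bV$ has a regular lift over $\cO_F$ that is crystalline over $K'$.
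\end{proposition}

\begin{proof}
Put $V\otimes F$ in block triangular form along a composition series. No difference $b_i-b_j$ equals $1$, so $H^2(G_K,\fn)=0$ by \eqref{eq:H2}. Let $U_{j,N}\to U_j$ be the given approximations. Choose integers $b_{j,N}\equiv b_j\pmod{(p-1)p^N}$ so that every weight of $U_{j,N}(b_{j,N})$ exceeds every weight of the later blocks by at least $2$. Lemma~\ref{lem:newton}, with $\fa=0$, gives representations with these diagonal blocks that tend to $V\otimes F$. For large $N$ they lift $\bV$.

If $X$ is a crystalline representation of $G_{K'}$ with all weights at least $2$, then $H^2(G_{K'},X)=0$. The Euler characteristic formula and \cite[Corollary~3.8.4]{BK} then give $H^1_f(G_{K'},X)=H^1(G_{K'},X)$. By induction on the number of blocks, our lifts are crystalline over $K'$. They are regular by the choice of the $b_{j,N}$.
\end{proof}

\section{Differential equations and a gluing criterion}\label{sec:glue}

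\subsection{Small differential equations}

The first assertion below is a case of Levelt's normal form.

\begin{lemma}\label{lem:ode}
Let $\cE$ be a Banach $\Qp$-algebra and $A=\sum_{j\geq0}A_js^j\in\cE[[s]]$. Assume that $A_0$ is killed by a polynomial whose roots are distinct integers. Let $Y\in\cE((s))^\times$ satisfy $s\,dY/ds=p^NYA$. Then
\[
 Y=C\,s^{p^NA_0}H,\qquad C\in\cE^\times,\quad H=1+\sum_{j\ge1}H_js^j.
\]
Suppose also that $\|A_j\|\le C_1\varrho_0^{-j}$ for all $j$, and let $\varrho<\varrho_0$. Then $H$ can be chosen so that it converges on $|s|\le\varrho$ for large $N$, and $\sup_{j\ge1}\|H_j\|\varrho^j\to0$ as $N\to\infty$. The rate depends only on $A_0,C_1,\varrho_0,\varrho$.
\end{lemma}

\begin{proof}
The operator $\ad A_0$ is diagonalizable, with a finite set $\Sigma\subset\Z$ of eigenvalues. Define $H_j$ in the image and $G_j$ in the kernel of $j+p^N\ad A_0$ recursively by
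\[
 s\,dH/ds=p^N(HA-A_0H)-GH,\qquad G=\sum_{j\ge1}G_js^j .
\]
The sum $G(1)=\sum G_j$ is finite, and it is nilpotent because it involves only negative eigenvalues of $\ad A_0$. The invertible series $C=YH^{-1}s^{-p^NA_0}$ satisfies $s\,dC/ds=C\,G(1)$. Comparing coefficients shows that $C$ is constant and $G(1)=0$. Hence $G=0$.

Put $h_j=\|H_j\|\varrho_0^j$. The recursion gives $h_j\le\kappa_j\max_{i<j}h_i$, where
\[
 \kappa_j=p^{b-N}\max\{|j+p^N\sigma|_p^{-1}:\sigma\in\Sigma,\ j+p^N\sigma\ne0\}
\]
and the integer $b\ge0$ depends only on $A_0$ and $C_1$. Let $N\geq b$. Then $\log_p\max(1,\kappa_j)$ is at most the number of pairs $(\sigma,l)$ with $l>N-b$ and $p^l\mid j+p^N\sigma\neq0$. For $j\le J$ these integers have absolute value $O(J+p^N)$. Counting the nonzero multiples of $p^l$ in that range gives
\[
 \sum_{j\le J}\log_p\max(1,\kappa_j)\le C_2(1+Jp^{-N}),
 \qquad\text{so}\qquad h_J\le p^{C_2(1+Jp^{-N})},
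\]
with $C_2$ independent of $J$ and $N$. For large $N$ we get $\|H_j\|\varrho^j\le p^{C_2}(\varrho/\varrho_0)^{j/2}$ for all $j$. For fixed $j$ we have $\kappa_j\to0$, and so $H_j\to0$. These two facts prove the lemma.
\end{proof}

\subsection{A cyclic basis}

For the rest of this section $K/\Qp$ is tamely ramified, and $U$ is an irreducible tame $F$-representation of dimension $n$, with action $\tau$. Write $K=K_0(\varpi^{1/e})$ with $\varpi$ a uniformizer of $K_0$, and extend this to a compatible choice of $\varpi^s$ for $s\in\Q$. For $s\in\Lambda=\Z_{(p)}/e^{-1}\Z$, put
\[
 \chi_s(g)=g(\varpi^s)/\varpi^s\in\breve K_0^\times\qquad(g\in G_K).
\]
These cocycles restrict to the tame characters of $I_K$ of finite order. Let $G_K$ act diagonally on $U\otimes_{\Qp}\breve K_0$, let $\varphi$ act through the second factor, and set
\[
 D_s=\{v\in U\otimes_{\Qp}\breve K_0: gv=\chi_s(g)v\text{ for all }g\in G_K\},
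 \qquad D=\bigoplus_{s\in\Lambda}D_s.
\]
Unramified descent on each inertial eigenspace gives $D\otimes_{K_0}\breve K_0=U\otimes_{\Qp}\breve K_0$. We have $\varphi(D_s)=D_{ps}$, and $D$ is free of rank $n$ over
\[
 R=K_0\otimes_{\Qp}F=\prod_{j\in\Z/c}R_j,\qquad p^c-1=\gcd(q-1,|k|-1).
\]
The fields $R_j$ are numbered so that $\varphi(R_j)=R_{j+1}$. Any of them may be taken as $R_0$.

Choose $a\in\Z_{(p)}$ and $0\ne v_0\in R_0D_a$. Put $v_i=\varphi^iv_0\in R_iD_{p^ia}$ and $d=nc$. The $R\otimes_{K_0}\breve K_0$-span of the $v_i$ is stable under $\varphi$ and $G_K$, so it comes from a subrepresentation of $U$. Irreducibility therefore gives $D=\bigoplus_{i=0}^{d-1}R_iv_i$. The coefficient $\gamma$ of $v_0$ in $v_d$ is nonzero since $\varphi$ is bijective, so $p^da=a$ in $\Lambda$. Let $L$ be the least positive multiple of $c$ with $p^La=a$ in $\Lambda$. Then $L\mid d$ and
\[
 v_d=\gamma\Bigl(v_0+\sum_{0<i<d,\ L\mid i}\beta_iv_i\Bigr),\qquad\beta_i\in R_0.
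\]
We index $v_0,\dots,v_{d-1}$ by $\Z/d$ and write $R$-linear maps as matrices, with $Yv_j=\sum_iY_{ij}v_i$. With $E_{i0}$ the elementary matrices, we have on $D$
\begin{equation}\label{eq:phi}
 \varphi=\beta\varphi_0,\qquad\beta=1+\sum_{0<i<d,\ L\mid i}\beta_iE_{i0},
\end{equation}
where $\varphi_0$ is semilinear, $\varphi_0v_i=v_{i+1}$ for $i<d-1$, and $\varphi_0v_{d-1}=\gamma v_0$.

\subsection{Period rings}

Let $\Ainf=W(\cO_{\mathbb C_p^\flat})$, so that $\breve K_0\subset\Ainf[1/p]$. Put
\begin{gather*}
 m=e(p^d-1),\qquad w=[(\varpi^{1/m})^\flat],\qquad u^s=w^{ms}\quad(s\in m^{-1}\Z),\\
 z=u/\varpi,\qquad\xi=1-z.
\end{gather*}
The element $\varpi-u$ generates the kernel of $\Ainf\to\cO_{\mathbb C_p}$. For $r>0$ let $|\sum[x_j]p^j|_r=\max_j|x_j^\sharp|^rp^{-j}$. Fix $r=2/3$, so that $r<1<pr$. Let $B_r$, $B_{pr}$ and $B$ be the completions of $\Ainf[1/p,1/u]$ for $|\ |_r$, for $|\ |_{pr}$, and for their maximum $\|\ \|$. Note that $|z|_r>1>|z|_{pr}$. The group $G_K$ acts isometrically on these rings, and $\varphi:B_{pr}\to B_r$ is an isometry.

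Gluing the two ends of the annulus defined by $B$ along $\varphi$ gives the Fargues--Fontaine curve, and $\xi=0$ is its point $\infty$. We use the following standard facts; see \cite[Chapters~8, 10 and~11]{FF} and \cite[Section~II.2]{FS}.
\begin{enumerate}[label=(B\arabic*),leftmargin=3em]
\item The ring $B$ embeds $G_K$-equivariantly in $\BdR^+$, and $\xi$ maps to a uniformizer.
\item The sequence $0\to\Qp\to B\xrightarrow{1-\varphi}B_r\to0$ is exact. This is the cohomology of the structure sheaf.
\item Let $(D,\varphi')$ be an isocrystal over $K_0$. The elements $x\in D\otimes B[1/\xi]$ with $\varphi'x=x$ in $D\otimes B_r$ form the subspace $(D\otimes\Bcris)^{\varphi'=1}$ of $D\otimes\BdR$. Both are the sections of the associated vector bundle away from $\infty$.
\end{enumerate}

\subsection{The criterion}

Let $\cA=K_0[w,w^{-1},\xi^{-1}]$ and $\vartheta=u\,d/du$. Grade $\cA$ by $\Lambda$, giving $u^s$ the class of $s$. Let $\alpha=(\alpha_i)_{i\in\Z/d}$ have entries in $m^{-1}\Z$ and be of one of two types:
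\begin{enumerate}[leftmargin=3em]
\item[(P)] all $\alpha_i$ are integers;
\item[(C)] $\alpha_i=p^ia$ in $\Lambda$ for all $i$.
\end{enumerate}
Put $\alpha_i'=p\alpha_{i-1}$, and view $\alpha$ and $\alpha'$ as diagonal matrices. In type (C), let $\cE=\End_R(D)$ and $K'=K$. In type (P), let $\cE\subset\End_R(D)$ be the subalgebra preserving each $D_s$, and let $K'=K(\varpi^{1/m})$. In both types $\beta\in\cE$, and $K'/K_0$ is totally ramified.

\begin{proposition}\label{prop:glue}
Let $A=A^\circ(w)/\xi$, where $A^\circ\in\cE[w]$ has degree at most $m$. Assume the following.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.4em]
\item $A(0)=\alpha$ and $A(\infty)=\beta\alpha'\beta^{-1}$.
\item Under each $K_0$-algebra map $R\to\overline K$, the residue $\Theta=-A^\circ(\varpi^{1/m})$ becomes an $n\times n$ matrix with distinct integer eigenvalues.
\item For each $N$ with $p^N\equiv1\pmod m$, the equation $\vartheta Y=p^NYA$ has a solution $Y\in(\cE\otimes_{K_0}\cA)^\times$ whose $j$th column is homogeneous of class $\alpha_j$, for every $j$.
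\end{enumerate}
Then $U$ is a limit of regular $F$-representations of $G_K$ that are crystalline over $K'$.
\end{proposition}

\begin{proof}
Let $N\to\infty$ through the values in (c). We identify $D\otimes_{K_0}B$ with $U\otimes_{\Qp}B$.

\emph{Step 1: Frobenius.} The $j$th coefficient of $A$ has norm $O(p^{j/m})$ in the expansion in $w$, and $O(p^{-j/m})$ in the expansion in $1/w$. Lemma~\ref{lem:ode}, applied with $s=w$ and with $s=1/w$, gives $C_0,C_\infty\in\cE^\times$ such that
\[
 Y=C_0u^{p^N\alpha}H_0\ \text{ over }B_{pr},\qquad
 Y=C_\infty u^{p^N\alpha'}\beta^{-1}H_\infty\ \text{ over }B_r,
\]
where $H_0\to1$ and $H_\infty\to1$. Define a new Frobenius on $D$ by $\varphi'=C_\infty\varphi_0C_0^{-1}$. As semilinear operators, $\varphi_0u^{p^N\alpha}=u^{p^N\alpha'}\varphi_0$. So \eqref{eq:phi} gives
\[
 Y^{-1}\circ\varphi'\circ Y=P\circ\varphi,\qquad P=H_\infty^{-1}\varphi(H_0)\longrightarrow1
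 \ \text{ in }\End_F(U)\otimes_{\Qp}B_r.
\]
By (B2), $1-\varphi$ has a bounded linear section $\Sigma$. For large $N$ the equation $Z=1+\Sigma((P-1)\varphi(Z))$ has a solution $Z\in\End_F(U)\otimes B$ by contraction, and $Z\to1$. It satisfies $Z=P\varphi(Z)$. Thus $\Omega=YZ$ satisfies
\begin{equation}\label{eq:Omega}
 \varphi'\circ\Omega=\Omega\circ\varphi.
\end{equation}

\emph{Step 2: the Galois action.} For $g\in G_K$, write $g$ also for the operator $\tau(g)\otimes g$ on $U\otimes B$. Let $g'=g$ in type (P), and let $g'$ be the operator $1\otimes g$ on $D\otimes B$ in type (C). Then $g'$ commutes with $\varphi'$, and $g'=1\otimes g$ on $D\otimes B$ for $g\in G_{K'}$.

We have $g(w)=\chi_{1/m}(g)\eta w$, where $\eta\in\Ainf$ maps to $1$ in $\cO_{\mathbb C_p}$. The homogeneity in (c) gives, in both types,
\begin{equation}\label{eq:gal}
 Y^{-1}\circ g'\circ Y=Y(w)^{-1}Y(\eta w)\circ g.
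\end{equation}
We claim that $Y(w)^{-1}Y(\eta w)$ lies in $\cE\otimes B$ and tends to $1$ uniformly in $g$.

Put $T=\eta-1$ and $S=T/\xi$. Since $\varpi-u$ divides $T$ in $\Ainf$, we have $S\in\varpi\Ainf$ and $zS\in u\Ainf$. Hence $S$, $zS$ and $T=S-zS$ have norm at most $p^{-r}$. For an auxiliary variable $s$,
\[
 1-z(1+sT)^m=\xi\,\Psi(s),\qquad \Psi(s)=1-zS\sum_{j=1}^m\binom mjT^{j-1}s^j .
\]
Both $\Psi(s)$ and $1+sT$ are units in $B\langle s\rangle$. So $G(s)=Y(w)^{-1}Y((1+sT)w)$ is defined over $B\langle s\rangle[1/\xi]$. It satisfies $G(0)=1$ and
\[
 s\frac{dG}{ds}=p^NG\cdot\frac{msS\,A^\circ((1+sT)w)}{(1+sT)\Psi(s)}.
\]
The last factor is a power series over $\cE\otimes B$ without constant term. Its $j$th coefficient has norm $O(p^{-rj})$, uniformly in $g$. Thus $G$ is the unique formal solution with constant term $1$, and it has coefficients in $\cE\otimes B$. Lemma~\ref{lem:ode} with $\varrho=1$ proves the claim on setting $s=1$.

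\emph{Step 3: the approximations.} By \eqref{eq:gal} and the claim, $\Omega^{-1}g'\Omega=\tau_N(g)\circ(1\otimes g)$ on $U\otimes B$, where $\tau_N(g)\in\End_F(U)\otimes B$ is continuous in $g$ and tends to $\tau(g)$ uniformly. This operator commutes with $\varphi$ by \eqref{eq:Omega}, so $\tau_N(g)\in\End_F(U)$ by (B2). Hence $\tau_N$ defines a representation $U_N$ of $G_K$, and $U_N\to U$.

By \eqref{eq:Omega} and (B3), $\Omega$ restricts to a $G_{K'}$-equivariant map $U_N\to D\otimes\Bcris$. Since $\Omega$ is invertible over $\BdR$, the induced map
\[
 \Hom_{K_0}(D,K_0)\longrightarrow\Hom_{G_{K'}}(U_N,\Bcris)
\]
is injective. As $\dim_{K_0}D=\dim_{\Qp}U_N$, the representation $U_N$ is crystalline over $K'$.

Finally, $\Omega$ identifies $U_N\otimes\BdR^+$ with the lattice $Y(D\otimes\BdR^+)$ in $D\otimes\BdR$. The Hodge--Tate weights at an embedding $\iota$ of $F$ are therefore the exponents of the elementary divisors of the $\iota$-component of $Y$. In the local coordinate $\xi$ at $w=\varpi^{1/m}$, the equation reads $\xi\,dY/d\xi=p^NY(-A^\circ/z)$. By Lemma~\ref{lem:ode}, this component of $Y$ equals $C\xi^{p^N\Theta}H$ with $C$ and $H$ invertible over $\BdR^+$. So the weights are the eigenvalues of $p^N\Theta$, which are distinct by (b).
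\end{proof}

\section{Approximating tame representations}\label{sec:tame}

Let $K/\Qp$ again be an arbitrary finite extension, and let $U$ be an irreducible tame $F$-representation. If $I_K$ acts on $U$ by scalars, let $\psi_U:I_K\to F^\times$ be the scalar character. Otherwise let $\psi_U=\det U|_{I_K}$. Consider the condition
\begin{equation}\label{eq:star}
 \psi_U=\psi^e|_{I_K}\quad\text{for some tame character }\psi:G_K\to F^\times.
\end{equation}

\begin{theorem}\label{thm:approx}
There is a finite tamely ramified extension $K'/K$ such that $U$ is a limit of regular $F$-representations of $G_K$ that are crystalline over $K'$. One can take $K'=K$ if \eqref{eq:star} holds, or if $K$ embeds in $F$.
\end{theorem}

\begin{proof}
The field $K$ and its maximal subfield tamely ramified over $\Qp$ have the same Galois group modulo wild inertia. The hypotheses pass to that subfield, and the conclusion is preserved by restriction. So we may assume that $K$ is tamely ramified, and we use the notation of Section~\ref{sec:glue}.

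At an embedding of $F$ belonging to $R_0$, the inertial characters of $U$ are the $\chi_{p^{jc}a}$ with $0\le j<n$. Thus inertia acts by scalars exactly when $L=c$. At this embedding $\psi_U=\chi_b$, where $b=a$ if $L=c$, and $b=a(p^d-1)/(p^c-1)$ if $L>c$. A tame character $G_K\to F^\times$ has order dividing $p^c-1$ on inertia. Hence \eqref{eq:star} implies
\begin{equation}\label{eq:b}
 b\in e^{-1}\Z+(p^c-1)^{-1}\Z.
\end{equation}

We construct $\alpha$ and $A$ as in Proposition~\ref{prop:glue}. Put $\mu=\alpha'-\alpha$. In each case below, $\alpha$ is required to lie in a coset of $\Z^d$ and in a nonempty open cone. The map $\alpha\mapsto\mu$ is invertible, so the eigenvalues listed below are distinct for $\alpha$ outside finitely many affine hyperplanes. We choose $\alpha$ in this way, which gives (b). Multiplying $\alpha$ by $p^N\equiv1\pmod m$ preserves the coset and the cone, and multiplies $A$ by $p^N$. So for (c) it suffices to solve $\vartheta Y=YA$.

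Our starting point is the matrix
\begin{equation}\label{eq:A}
 \frac{\alpha-z\beta\alpha'\beta^{-1}}{\xi}=\Delta+\Gamma,
\end{equation}
where
\[
 \Delta=\alpha-\frac z\xi\mu,\qquad
 \Gamma=\frac z\xi\sum_{0<i<d,\ L\mid i}\beta_i(\alpha_i'-\alpha_0')E_{i0}.
\]
It satisfies (a), and its residue has eigenvalues $\mu_i$. If $\mu$ is integral, then $Y_\Delta=u^\alpha\xi^\mu$ solves $\vartheta Y_\Delta=Y_\Delta\Delta$. To pass from $\Delta$ to $\Delta+\Gamma$, put $Y=(1+X)Y_\Delta$, where $X$ is supported in column $0$ and $X_{00}=0$. The equation becomes $\vartheta X=Y_\Delta\Gamma Y_\Delta^{-1}$. It is therefore enough that the differentials
\begin{equation}\label{eq:forms}
 (Y_\Delta)_{ji}\,u^{-\alpha_0}\xi^{-\mu_0-1}\,dz\qquad(0<i<d,\ L\mid i)
\end{equation}
have primitives in $\cA$. These differentials have class $0$, so the primitives can be taken of class $0$, and $Y$ is homogeneous as required. The same reduction applies to any block diagonal $\Delta$ in which the index $0$ forms its own block.

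\emph{Case 1: the general statement, and the case $L=c$ of \eqref{eq:star}.} For the general statement take $\alpha$ integral, of type (P). If $L=c$ and \eqref{eq:b} holds, choose the representative $a$ with $(p^c-1)a\in\Z$, and take $\alpha_i\equiv p^ia\pmod\Z$, of type (C). In both situations $\mu$ is integral, and $\alpha_i-\alpha_0\in\Z$ for $L\mid i$. Require $\alpha_0<\alpha_1<\dots<\alpha_{d-1}$, and let $A$ be \eqref{eq:A}. The nonzero differentials \eqref{eq:forms} are constant multiples of
\[
 z^{\alpha_i-\alpha_0}(1-z)^{\mu_i-\mu_0-1}dz.
\]
Such a differential is regular at $z=0$. It is regular at $z=\infty$ because the integer $\alpha_i'-\alpha_0'=p(\alpha_{i-1}-\alpha_{d-1})$ is negative. Its only possible pole is $z=1$, so it has no residue and is exact.

\emph{Case 2: $K$ embeds in $F$.} Choose $R_0$ to contain an $e$th root $\pi$ of $\varpi$. Take $\alpha_i\equiv p^{i_0}a\pmod\Z$, where $i_0$ is the least nonnegative residue of $i$ modulo $L$, with the inequalities of Case~1. This is of type (C). Let $\Pi$ be the projector onto the indices divisible by $L$, and let $h=e(p^L-1)a\in\Z$. Then $\mu-(h/e)\Pi$ is integral.

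Let $A_1$ be \eqref{eq:A} with $\alpha'$ replaced by $\alpha'-(h/e)\Pi$. The argument of Case~1 gives a solution $Y_1$ for $A_1$, commuting with $\Pi$. The polynomial $f=1-u^{1/e}/\pi$ has class $0$ and divides $\xi$ over $R_0$. Put
\[
 A=A_1+h\Pi\,\vartheta f/f,\qquad Y=Y_1f^{h\Pi}.
\]
Then $\vartheta Y=YA$. Condition (a) holds because $\vartheta f/f$ equals $0$ at $0$ and $1/e$ at $\infty$. The eigenvalues of the residue are $\mu_i$ for $L\nmid i$. For $L\mid i$ they are $\mu_i-h/e$ or $\mu_i-h/e+h$, according to the embedding. In passing from $\alpha$ to $p^N\alpha$, we also multiply $h$ by $p^N$.

\emph{Case 3: $L>c$ and \eqref{eq:star} holds.} Put $l=1+c$, so that $1<l\le d$. By \eqref{eq:b}, there is $\kappa\in e^{-1}\Z$ with
\[
 p^{d-l}(p^c-1)\kappa\equiv(p^d-1)a\pmod\Z.
\]
Define $\alpha$ modulo $\Z^d$ by $\alpha_0\equiv a$ and $\alpha_i\equiv p\alpha_{i-1}-\mu_i$, where $\mu_1\equiv\kappa$, $\mu_l\equiv-\kappa$, and all other $\mu_i\equiv0$. The choice of $\kappa$ ensures $\alpha_d\equiv\alpha_0$, and $\alpha$ is of type (C). We require
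\begin{equation}\label{eq:ineq}
 \alpha_l'>\alpha_1,\qquad\alpha_1'>\alpha_l .
\end{equation}
If $L=d$, we impose nothing more; these inequalities hold at $(1,\dots,1)$. If $L<d$, then $d\ge4c$ and $l\le d-2$, and we also require
\begin{equation}\label{eq:ineq2}
 \mu_0<0,\qquad\mu_i>0\ \ (i\ne0),\qquad\alpha_i>\alpha_0\ \ (0<i<d-1).
\end{equation}
All these inequalities hold at $(2,3,\dots,3,-1)$, so the cone is nonempty.

If $\kappa\in\Z$, keep $\Delta$ and $Y_\Delta$ as above. Suppose that $\kappa\notin\Z$. The class of $\alpha_l'-\alpha_1$ in $\Lambda$ is $p(p^c-1)a$, which is nonzero since $L>c$. So we can write
\[
 \alpha_l'-\alpha_1=h+\delta,\qquad\alpha_1'-\alpha_l=\tilde h+1-\delta,\qquad0<\delta<1,
\]
with integers $h,\tilde h$, which are nonnegative by \eqref{eq:ineq}. The number $\delta$ is unchanged when $\alpha$ is multiplied by $p^N$. Add to $\Delta$ the two entries
\[
 \Delta_{1l}=-\mu_1u^\delta/\xi,\qquad\Delta_{l1}=-\mu_lzu^{-\delta}/\xi .
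\]
They vanish at $0$ and $\infty$, so (a) is preserved. The residue of the block $\{1,l\}$ now has rank one, with integer eigenvalues $0$ and $\mu_1+\mu_l$.

A row $(u^{\alpha_1}P(z),u^{\alpha_1+\delta}Q(z))$ solves the equation of this block if and only if
\[
 \frac{dP}{dz}=(\vartheta-h)Q=-\frac{\mu_1P+\mu_lQ}{1-z}.
\]
In terms of coefficients, this says
\[
 (j+1)P_{j+1}=(j-h)Q_j,\qquad(j-h+\mu_l)Q_j=(j-\mu_1)P_j .
\]
Since $\mu_l\notin\Z$, there is a unique power series solution with $P_0=1$. It has $P_{h+1}=0$, so $P$ and $Q$ are polynomials. Exchanging the two indices and replacing $h$ by $\tilde h$ gives polynomials $\tilde P,\tilde Q$ with $\tilde P(0)=1$, such that
\[
 \begin{pmatrix}u^{\alpha_1}P&u^{\alpha_1+\delta}Q\\ u^{\alpha_l-\delta}z\tilde Q&u^{\alpha_l}\tilde P\end{pmatrix}
\]
solves the block. Its columns have classes $\alpha_1$ and $\alpha_l$. Its determinant is $u^{\alpha_1+\alpha_l}\xi^{\mu_1+\mu_l}$, as one sees from the trace of the equation and the leading term at $0$. So the matrix is invertible over $\cA$. Together with the entries $u^{\alpha_i}\xi^{\mu_i}$ at the other indices, it defines $Y_\Delta$.

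For either value of $\kappa$, take $A=\Delta+\Gamma$. If $L=d$, then $\Gamma=0$ and we are done. If $L<d$, the index $0$ forms its own block, and $L\nmid d-1$. By \eqref{eq:ineq2}, the entries $(Y_\Delta)_{ji}$ in \eqref{eq:forms} are linear combinations of powers $u^x$ with $x>\alpha_0$, and $\xi^{-\mu_0-1}$ is a polynomial. So each differential \eqref{eq:forms} is a linear combination of terms $u^xdu$ with $x>0$, and is exact.

In every case Proposition~\ref{prop:glue} applies, and the theorem follows.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:det}}

Let $\mathcal X$ be the group of restrictions to $I_K$ of characters $G_K\to k^\times$. Local class field theory identifies $\mathcal X$ with $\Hom(\F_q^\times,k^\times)$, which is cyclic of order $\gcd(q-1,|k|-1)$.

\begin{lemma}\label{lem:char}
If $\psi:G_K\to W(k)^\times$ is crystalline, then its reduction restricts to an $e$th power in $\mathcal X$.
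\end{lemma}

\begin{proof}
On $\cO_K^\times$, a crystalline character has the form $x\mapsto\prod_jj(x)^{n_j}$, where $j$ runs over the embeddings $K\to\overline\Q_p$ and the integers $n_j$ are unique \cite[Appendix~B]{Con}. Hence $j\mapsto n_j$ is invariant under $\Gal(\overline\Q_p/W(k)[1/p])$. This group contains inertia, which permutes transitively the embeddings with a given restriction to $K_0$. So $\psi=\psi_0\circ N_{K/K_0}$ on $\cO_K^\times$, for a character $\psi_0:\cO_{K_0}^\times\to W(k)^\times$. The norm induces the $e$th power map on $\F_q^\times$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $V$ be the lift of Proposition~\ref{prop:nonres}. Apply Theorem~\ref{thm:approx} to the tame representations $U_j$ occurring in $V\otimes F$, and then apply Proposition~\ref{prop:reduce}. With $F=W(k)[1/p]$ and $K'$ the compositum of the resulting tame extensions, this proves (i). If $K$ embeds in $F$, we may take $K'=K$, which proves (iii).

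For (ii), let $F=W(k)[1/p]$. Each $\psi_{U_j}$ has order prime to $p$ and is invariant under conjugation by $G_K$, so it is the Teichm\"uller lift of an element of $\mathcal X$. If $\gcd(e,q-1,|k|-1)=1$, every element of $\mathcal X$ is an $e$th power. Then \eqref{eq:star} holds, and we may again take $K'=K$. Otherwise, choose $\overline\psi:G_K\to k^\times$ whose restriction is not an $e$th power in $\mathcal X$. By Lemma~\ref{lem:char}, applied to the determinant, $\overline\psi\oplus1^{\oplus(n-1)}$ has no crystalline lift over $W(k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Take $F=W(k)[1/p]$ and let $U=U_j$ be as above. By Proposition~\ref{prop:nonres}, its semisimplified reduction is $\sigma^{\oplus h}$, where $\sigma$ is a Tate twist of a composition factor of $\rhobar$. So $\sigma$ is absolutely irreducible, and $\det\sigma|_{I_K}$ is an $e$th power in $\mathcal X$ by Lemma~\ref{lem:char}.

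If $\dim\sigma=1$, then $\psi_U$ is the Teichm\"uller lift of $\sigma|_{I_K}$. If $\dim\sigma>1$, then inertia does not act by scalars, because $G_K/I_K$ is procyclic. In that case $\psi_U$ is the Teichm\"uller lift of $(\det\sigma)^h|_{I_K}$. Either way \eqref{eq:star} holds, and Theorem~\ref{thm:approx} and Proposition~\ref{prop:reduce} apply with $K'=K$.
\end{proof}

\end{document}
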